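\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand\NN{\mathbb{N}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\Cc{\mathcal C}
\newcommand\Gg{\mathcal G}
\newcommand\Ll{\mathcal L}
\newcommand\Mm{\mathcal M}
\newcommand\Vv{\mathcal V}
\newcommand\GL{\operatorname{GL}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\Inf{\mathrm{Inf}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Crossed products and simple groups]{Crossed products of graphs and the
recognition of finitely presented simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

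\begin{abstract}
We show that the set of finite presentations of simple groups is
$\Pi^0_2$-complete. The proof, phrased in terms of crossed products of graphs by non-free
actions, builds, from a counter machine, a finitely presented group which is
simple exactly when the machine halts from every configuration. We then apply
the construction to Dehn functions of simple groups and of subgroups of
right-angled Artin groups.
\end{abstract}

\maketitle

\section{Introduction}

By the theorem of Adian and Rabin, very few properties of a group can be decided
from a finite presentation (see \cite{Mil} for a survey). A finer problem, going
back to Boone and Rogers \cite{BR}, is to locate each property in the
arithmetical hierarchy. For example, having solvable word problem is
$\Sigma^0_3$-complete \cite{BR}, and being torsion-free is $\Pi^0_2$-complete
\cite{Lem}. For simplicity, the classical bounds do not meet. The definition
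shows that it is a $\Pi^0_2$ property, while the Adian--Rabin theorem shows only
that it is $\Sigma^0_1$-hard. The Boone--Higman embedding statement (see
\cite{BBMZ}) implies, by a diagonal argument, that simplicity is not
$\Sigma^0_1$, but that argument gives no completeness result. To our knowledge,
the exact complexity has not been determined.

A construction from the theory of higher-rank graphs resembles those with which we close the
gap. Given an action $\alpha$ of $\ZZ^l$ on a $k$-graph $\Lambda$, Farthing, Pask
and Sims \cite{FPS} absorb the action into the graph by adding edges whose
factorisation rules implement $\alpha$. The resulting $(k+l)$-graph models the
crossed product of $C^*(\Lambda)$ by $\ZZ^l$. Unlike a quotient graph, it
remembers the stabilisers of the action, even those elements which act
trivially. They use it to show that the crossed product is simple if and only if
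$\Lambda$ is $\alpha$-cofinal and $\alpha$-aperiodic.

In this article we prove that simplicity of finitely presented
groups is $\Pi^0_2$-complete (Corollary~\ref{cor:complete}). In particular, the
finite presentations of simple groups cannot be enumerated, even with an oracle
for the halting problem. The proof has two steps. First, an edge which implements
an automorphism carries one factorisation rule to another, so a single rule can
imply infinitely many. We take a crossed product of a $2$-graph by $\ZZ^3$, keep
one of its rules, and add edges implementing partial automorphisms, chosen so
that all the other rules follow exactly when a given machine always halts. This
gives a finitely presented group with an integral representation whose
faithfulness is a $\Pi^0_2$-complete question. Second, the representation gives a
non-free action $\alpha$ on a $1$-graph. The crossed product by $\alpha$ has a
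finitely presented Thompson group, whose commutator subgroup is simple precisely
when the graph is $\alpha$-aperiodic.

Several ingredients have earlier sources. For faithful representations, the
groups in the second step are those of Scott \cite{Sco1, Sco2} and Nekrashevych
\cite{Nek}; see \cite{EP} for the link with actions on graphs, and \cite{Li} for
finiteness properties in a setting that allows unfaithful actions. The arguments
of that step are standard, and we give them because we need presentations
computed without knowing whether the action is faithful. The first step is the
new one. Its closest relatives are the residually finite solvable groups which
Kharlampovich, Myasnikov and Sapir \cite{KMS} build from machines that always
halt, and the undecidability results for fibre products in \cite{Bri, BW}. Stable
letters are used to simulate machines as in \cite{AC}, and relators are imposed
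at a prescribed set of heights as in \cite{Lea}. The arithmetic coding of
machines comes from \cite{Min, Con, KS}.

Section~\ref{sec:prelims} fixes notation and collects the results that we quote.
In Section~\ref{sec:links} we adjoin partial automorphisms to a crossed-product
graph and prove Theorem~\ref{thm:links}, which decides when the resulting group
embeds naturally in a fixed right-angled Artin group. In
Section~\ref{sec:thompson} we present the Thompson group of a crossed product and
characterise its simplicity. The main result, Theorem~\ref{thm:main}, is proved
in Section~\ref{sec:main}.

We finish in Section~\ref{sec:dehn} with an application. Exponential lower bounds
on Dehn functions were obtained for simple groups in \cite{Zar}, and for
subgroups of right-angled Artin groups in \cite{Bri}. We show that neither class
admits a recursive upper bound, even when the simple groups are required to have
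word problem in co-NP.

\section{Preliminaries}\label{sec:prelims}

Throughout, $0 \in \NN$ and $[g,h] = ghg^{-1}h^{-1}$. Simple groups are
nontrivial.

\subsection{The arithmetical hierarchy}
A set is $\Sigma^0_1$ if it is recursively enumerable. It is $\Pi^0_2$ if it has
the form $\{n : (n,i) \in E \text{ for all } i\}$ with $E$ recursively
enumerable, and it is $\Sigma^0_2$ if its complement is $\Pi^0_2$. A $\Pi^0_2$ set
is \emph{complete} if every $\Pi^0_2$ set is many-one reducible to it. Let
$(W_n)$ be a standard list of the recursively enumerable subsets of $\NN$. Then
$\Inf := \{n : W_n \text{ is infinite}\}$ is $\Pi^0_2$-complete, and is not
$\Sigma^0_2$ \cite[Chapter~IV]{Soa}.

\subsection{Counter machines}
A \emph{counter machine} has finitely many counters with values in $\NN$, and a
finite set $Q$ of states containing a halting state $0$. Every other state
carries one instruction, of one of the forms
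\begin{itemize}
\item add $1$ to a specified counter and go to state $q'$; or
\item if a specified counter is positive, subtract $1$ from it and go to state
$q'$, and otherwise go to state $q''$.
\end{itemize}
A \emph{configuration} is a state together with values for the counters. From an
index for a recursively enumerable set, one can compute a machine which, started
in its initial state with counters $(i,0,\dots,0)$, halts if and only if $i$
belongs to the set \cite{Min}. The next lemma uses a standard clock argument
(compare \cite{KS}).

\begin{lemma}\label{lem:clock}
From $n$ one can compute a counter machine $M_n$ such that
\begin{enumerate}
\item if $n \in \Inf$, then $M_n$ halts from every configuration; and
\item if $n \notin \Inf$, then the set of configurations from which $M_n$ halts
is not recursive.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a recursively enumerable set $J$ which is not recursive. Compute a machine
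$N_n$ which halts on input $i$ if and only if $i \in J$ or $|W_n| \ge i$. It
halts on all inputs if $n \in \Inf$, and otherwise its halting set differs from
$J$ by a finite set.

The machine $M_n$ has the counters of $N_n$ and four more, called input, bound,
clock and scratch. It works in rounds. In each round it first empties the clock,
the scratch counter and the counters of $N_n$. Next it adds $1$ to the bound,
copies the bound to the clock, and copies the input to the first counter of
$N_n$, using the scratch counter to restore the originals. It then runs $N_n$
from its initial state, subtracting $1$ from the clock before each instruction.
If $N_n$ halts, so does $M_n$. If the clock runs out first, a new round begins.

Each loop within a round decreases a counter which that loop never increases. So
from any configuration, $M_n$ either halts or reaches the start of a round. From
the start of a round with input $i$, it halts if and only if $N_n$ halts on $i$.
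Both assertions follow.
\end{proof}

\subsection{Right-angled Artin groups and HNN extensions}\label{sec:hnn}
A \emph{right-angled Artin group} is given by a set of generators and relations
saying that certain pairs of them commute. Killing generators defines
retractions. Hence any subset of the generators generates the right-angled Artin
group with the induced relations, and two distinct generators commute only if
they are required to. Every finitely generated right-angled Artin group embeds in
some $\GL_d(\ZZ)$ \cite{HW, DJ}.

Our HNN extensions have finitely many stable letters. The base group embeds in
the extension, and by Britton's lemma a reduced word involving a stable letter is
nontrivial \cite[Section~IV.2]{LS}. We use the following consequence. Suppose
that a homomorphism between two HNN extensions matches the stable letters
bijectively, and restricts to an injection between the base groups under which
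the preimage of each associated subgroup is the corresponding associated
subgroup. Then it takes reduced words to reduced words, and so is injective.

\subsection{Higman--Thompson groups}\label{sec:V}
Let $X$ be an alphabet whose size $m$ is even and at least $4$. Two words are
\emph{incomparable} if neither is a prefix of the other. A \emph{code} is a
finite set $\Cc$ of words such that the cylinders $wX^\NN$, $w \in \Cc$,
partition $X^\NN$. To \emph{subdivide} $\Cc$ at $w$ is to replace $w$ by the
words $wx$, $x \in X$. A map $f$ \emph{carries} $w$ to $w'$ if $f(wy) = w'y$ for
all $y \in X^\NN$, and we then write $f(w) = w'$.

The group $V$ consists of the homeomorphisms of $X^\NN$ which carry each word of
some code to a word. It is infinite, finitely presented and simple. The subgroup
fixing $xX^\NN$ pointwise, where $x \in X$, is Higman's group $G_{m,m-1}$, which
is finitely generated. These facts are proved in \cite{Hig}.

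Any nonempty word can be carried to any other by an element of $V$, and the same
is true of ordered pairs of incomparable words. Indeed, since $m \ge 4$, both
lists extend properly to codes. The sizes of these codes are congruent modulo
$m-1$, so they can be made equal by subdividing at the added words.

\subsection{Crossed products of graphs}
We use the conventions of \cite{KP}. A $k$-graph is a countable category
$\Lambda$ with a degree functor to $\NN^k$ such that each path of degree $p+q$
factorises uniquely into paths of degrees $p$ and $q$. A $1$-graph is the path
category of a directed graph. We write $v\Lambda^p$ for the paths of degree $p$
with range $v$, $v\Lambda^\infty$ for the infinite paths with range $v$, and
$\sigma^p$ for the shift maps.

Let $\alpha$ be an action of a countable group $G$ on $\Lambda$ by automorphisms.
The \emph{crossed product} $\Lambda \times_\alpha G$ is the category with objects
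$\Lambda^0$, morphisms $\Lambda \times G$, and
\[
r(\lambda,g) = r(\lambda), \quad s(\lambda,g) = \alpha_g^{-1}(s(\lambda)), \quad
(\mu,g)(\nu,h) = (\mu\alpha_g(\nu), gh).
\]
When $G = \ZZ^l$, the subcategory $\Lambda \times \NN^l$ is the crossed-product
$(k+l)$-graph of \cite[Proposition~3.2]{FPS}. Following
\cite[Definition~4.1]{FPS}, we call $\Lambda$ \emph{$\alpha$-aperiodic} if, for
each vertex $v$ and all distinct $(p,g), (q,h) \in \NN^k \times G$, the maps
$\sigma^p \circ \alpha_g$ and $\sigma^q \circ \alpha_h$ differ somewhere on
$v\Lambda^\infty$.

\section{Partial automorphisms of a crossed-product graph}\label{sec:links}

In this section we encode counter machines in the factorisation rules of a
crossed product.

Consider the $2$-graph with one vertex, blue edges $a_p$ and red edges $b_p$
indexed by $p \in \ZZ^3$, and factorisation rules $a_p b_q = b_q a_p$. Let
$\ZZ^3$ act by translating indices. The crossed-product $5$-graph is a monoid,
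and its universal group is
\begin{equation}\label{eq:K}
K := \big(F(a_p : p \in \ZZ^3) \times F(b_p : p \in \ZZ^3)\big) \rtimes \ZZ^3,
\end{equation}
where $F(\,\cdot\,)$ denotes a free group. This group is generated by $\ZZ^3$,
$a := a_0$ and $b := b_0$, since $a_p = pap^{-1}$ and $b_p = pbp^{-1}$. It needs
one relation $[a,b_p] = 1$ for each orbit of factorisation rules. We shall keep
only the relation with $p = 0$, and add generators which move some red edges
while fixing the corresponding blue ones.

\begin{dfn}\label{dfn:links}
A \emph{coordinate subgroup} of $\ZZ^3$ is one generated by a subset of the
standard basis. A \emph{link} is a triple $(L,u,u')$ in which $L$ is a coordinate
subgroup and $u,u' \in \ZZ^3$. It \emph{joins} $u+l$ to $u'+l$ for each
$l \in L$. Given a finite list $\Ll = (L_e,u_e,u'_e)_{e=1}^k$ of links, let
$C(\Ll)$ be the component of $0$ in the resulting undirected graph on $\ZZ^3$.
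Let $H(\Ll)$ be the group generated by $\ZZ^3$, $a$, $b$ and $t_1,\dots,t_k$
subject to $[a,b] = 1$ and, for each $e$,
\[
[t_e, L_e] = 1, \qquad [t_e,a] = 1, \qquad t_e b_{u_e} t_e^{-1} = b_{u'_e},
\]
where $b_p := pbp^{-1}$.
\end{dfn}

Using bases for $\ZZ^3$ and the $L_e$, we regard this as a finite presentation.

\begin{theorem}\label{thm:links}
There is a finitely generated right-angled Artin group $R$ with the following
property. From each finite list $\Ll$ of links one can compute a homomorphism
$\rho : H(\Ll) \to R$ which is injective if and only if $C(\Ll) = \ZZ^3$.
\end{theorem}

Before proving the theorem, we determine which factorisation rules hold in
$H(\Ll)$. For $C \subset \ZZ^3$, let $P_C$ be the right-angled Artin group on the
$a_p$ and $b_p$ whose relations are $[a_p,b_q] = 1$ for $q - p \in C$. Let
\[
K_C := P_C \rtimes \ZZ^3 = \langle \ZZ^3, a, b \mid [a,b_p] = 1 \text{ for } p \in C\rangle,
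\]
so that $K_{\ZZ^3} = K$. For a coordinate subgroup $L$ and $u \in \ZZ^3$, let
\[
K_C(L,u) := \langle L, a, b_u \rangle
 = \langle a_l, b_{u+l} : l \in L \rangle \rtimes L \le K_C.
\]

\begin{lemma}\label{lem:hnn}
Let $C = C(\Ll)$. Then $H(\Ll)$ is an HNN extension of $K_C$ in which the stable
letter $t_e$ conjugates $K_C(L_e,u_e)$ onto $K_C(L_e,u'_e)$. In particular,
$[a,b_p] = 1$ in $H(\Ll)$ if and only if $p \in C$.
\end{lemma}
\begin{proof}
Let $(L,u,u')$ belong to $\Ll$. The subgroup
$\langle a_l, b_{u+l} : l \in L\rangle$ of $P_C$ is the right-angled Artin group
with relations $[a_l, b_{u+l'}] = 1$ for $u + (l'-l) \in C$. Since $C$ is a
component, $u + (l'-l) \in C$ if and only if $u' + (l'-l) \in C$. Hence
\[
l \mapsto l, \qquad a_l \mapsto a_l, \qquad b_{u+l} \mapsto b_{u'+l} \qquad (l \in L)
\]
defines an isomorphism $K_C(L,u) \to K_C(L,u')$.

The HNN extension of $K_C$ along these isomorphisms has the presentation of
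$H(\Ll)$, together with the relations $[a,b_p] = 1$ for $p \in C$. In $H(\Ll)$ we
have
\[
t_e [a, b_{u_e + l}] t_e^{-1} = [a, b_{u'_e + l}] \quad\text{for all } l \in L_e.
\]
So for $p \in C$ the element $[a,b_p]$ is conjugate to $[a,b] = 1$, and the extra
relations are redundant. The last statement follows because $P_C$ embeds in the
HNN extension.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:links}]
Let $D := \ZZ^3 * \langle c \rangle$ with $c$ of infinite order, and for each
coordinate subgroup $L$ let $D_L := L * \langle c \rangle \le D$. Let $R$ be
obtained from $D \times D$ by adjoining, for each of the eight subgroups $L$, two
generators $y_L, z_L$ which commute with $D_L \times D_L$. Then $R$ is a
right-angled Artin group on $24$ generators.

Equivalently, $R$ is obtained by amalgamating $D \times D$ with each of the groups
$(D_L \times D_L) \times F(y_L,z_L)$ along $D_L \times D_L$. For
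$1 \le e \le k$, put $z_e := y_{L_e}^e z_{L_e} y_{L_e}^{-e}$. The elements $z_e$
with $L_e = L$ freely generate a subgroup of $F(y_L,z_L)$. By the normal form
theorem for amalgams, the subgroup
$R_0 := \langle D \times D, z_1, \dots, z_k\rangle$ is therefore the HNN extension
of $D \times D$ in which $z_e$ centralises $D_{L_e} \times D_{L_e}$. We change its
stable letters to
\[
\tau_e := (1,u'_e)\, z_e\, (1,u_e)^{-1}.
\]
The associated subgroups of $\tau_e$ are $D(L_e,u_e)$ and $D(L_e,u'_e)$, where
$D(L,u) := D_L \times u D_L u^{-1}$.

Define $\rho$ on generators by
\[
\rho(p) = (p,p) \ \ (p \in \ZZ^3), \quad \rho(a) = (c,1), \quad \rho(b) = (1,c),
\quad \rho(t_e) = \tau_e.
\]
Write $c_p := pcp^{-1}$. The element $\tau_e$ commutes with $(c,1)$ and with
$(l,l)$ for $l \in L_e$, and it conjugates $(1,c_{u_e})$ to $(1,c_{u'_e})$. So
$\rho$ is a homomorphism. It kills every $[a,b_p]$, so by Lemma~\ref{lem:hnn} it
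is not injective when $C(\Ll) \ne \ZZ^3$.

Now suppose that $C := C(\Ll) = \ZZ^3$, so that $H(\Ll)$ is an HNN extension of
$K$. We have $D = F(c_p : p \in \ZZ^3) \rtimes \ZZ^3$. By \eqref{eq:K}, $\rho$
maps $K$ isomorphically onto the group of pairs $(fp, f'p)$ with
$f,f' \in F(c_q : q \in \ZZ^3)$ and $p \in \ZZ^3$. Such a pair lies in $D(L,u)$ if
and only if
\[
p \in L, \qquad f \in \langle c_l : l \in L\rangle
\quad\text{and}\quad f' \in \langle c_{u+l} : l \in L\rangle.
\]
Thus the preimage of $D(L,u)$ in $K$ is $K_C(L,u)$. By Section~\ref{sec:hnn},
$\rho : H(\Ll) \to R_0$ is injective.
\end{proof}

A link can only translate. The next lemma shows that links nevertheless simulate
multiplication and division.

\begin{lemma}\label{lem:affine}
Let $Q$ be a finite set containing an element $0$. Let $\Gg$ be a graph on
$Q \times \ZZ$ specified by finitely many single edges and finitely many families
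of edges of the form
\begin{equation}\label{eq:family}
(q, ih+j) \sim (q', i'h + j') \qquad (h \in \ZZ),
\end{equation}
where $i,i' \ge 1$ and $j,j'$ are fixed integers. Then one can compute a finite
list $\Ll$ of links and a recursive surjection $\Phi : \ZZ^3 \to Q \times \ZZ$
such that $C(\Ll)$ is the preimage of the component of $(0,0)$ in $\Gg$.
\end{lemma}
\begin{proof}
Let $I$ consist of $1$ and all the multipliers $i,i'$ which occur. Choose a
bijection $\zeta : Q \times I \to \{0,\dots,N-1\}$ with $\zeta(0,1) = 0$, and
define
\[
\Phi(x,y,z) := (q, x + iy) \quad\text{when } z \equiv \zeta(q,i) \pmod N.
\]
Then $\Phi(0) = (0,0)$. Put in $\Ll$ the link $(\ZZ^3, 0, (0,0,N))$ and, for each
$(q,i) \in Q \times I$, the links
\begin{gather*}
\big(\ZZ \times \ZZ \times 0,\ (0,0,\zeta(q,i)),\ (-i,1,\zeta(q,i))\big), \\
\big(\ZZ \times 0 \times 0,\ (0,0,\zeta(q,i)),\ (0,0,\zeta(q,1))\big).
\end{gather*}
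These links join only points with the same image under $\Phi$. Used in the order
listed, they connect any point of $\Phi^{-1}(q,x)$ to $(x,0,\zeta(q,1))$. So the
components that they define are the fibres of $\Phi$.

For each family \eqref{eq:family}, add the link
\[
\big(0 \times \ZZ \times 0,\ (j,0,\zeta(q,i)),\ (j',0,\zeta(q',i'))\big).
\]
For each single edge $(q,j) \sim (q',j')$, add the link
\[
\big(0,\ (j,0,\zeta(q,1)),\ (j',0,\zeta(q',1))\big).
\]
The images under $\Phi$ of the pairs joined by the added links are exactly the
edges of $\Gg$, and the result follows.
\end{proof}

\begin{prop}\label{prp:machine}
From a counter machine $M$ one can compute a finite list $\Ll$ of links such that
$C(\Ll) = \ZZ^3$ if and only if $M$ halts from every configuration. If the set of
configurations from which $M$ halts is not recursive, then $H(\Ll)$ has
unsolvable word problem.
\end{prop}
\begin{proof}
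Assign distinct primes to the counters. A pair $(q,x) \in Q \times \ZZ$ with
$x \ne 0$ encodes the configuration with state $q$ whose counters are the
exponents of these primes in $x$. Define a graph $\Gg$ as follows, where $\ell$
is the prime of the counter used by the instruction at $q$, and $h$ ranges over
$\ZZ$.
\begin{itemize}
\item For an addition, join $(q,h)$ to $(q',\ell h)$.
\item For a subtraction, join $(q,\ell h)$ to $(q',h)$, and join $(q,\ell h+j)$
to $(q'',\ell h+j)$ for $0 < j < \ell$.
\item Join $(0,h)$ to $(0,h+1)$, and join each $(q,0)$ to $(0,0)$.
\end{itemize}
Let $Z$ be the set of pairs $(q,x)$ with $q = 0$ or $x = 0$. It lies in the
component of $(0,0)$. Every edge either has both ends in $Z$, or joins a pair
outside $Z$ to its unique successor, which encodes the next configuration of $M$.
So the union of $Z$ with the set of pairs encoding configurations from which $M$
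halts is connected, and no edge leaves it. This union is therefore the component
of $(0,0)$.

Apply Lemma~\ref{lem:affine} to obtain $\Ll$. The first assertion is then
immediate. By Lemma~\ref{lem:hnn}, a solution to the word problem of $H(\Ll)$
decides membership of $C(\Ll)$, and hence decides from which configurations $M$
halts.
\end{proof}

\section{Simplicity of Thompson groups of crossed products}\label{sec:thompson}

In this section we attach a group to a crossed product, and prove an analogue for
this group of the simplicity criterion \cite[Theorem~4.2]{FPS}.

Let $\Lambda$ be a $1$-graph, and let $\alpha$ be an action of $G$ on $\Lambda$
which is transitive on vertices; transitivity takes the place of
$\alpha$-cofinality. Fix a vertex $v$, let $A \le G$ be its stabiliser, and let
$X := v\Lambda^1$. We assume that $|X|$ is finite, even and at least $4$.

The morphisms of $\Lambda \times_\alpha G$ with range and source $v$ form a
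monoid $\Mm$, which acts on $v\Lambda^\infty$ by
$(\lambda,g) \cdot y := \lambda\alpha_g(y)$. Let $\gamma : \Mm \to G$ be the
homomorphism $(\lambda,g) \mapsto g$, and identify $g \in A$ with
$(v,g) \in \Mm$. For each $x \in X$, choose $g_x \in G$ with
$\alpha_{g_x}(v) = s(x)$, and put $s_x := (x,g_x)$. Composition in the crossed
product gives the factorisation rules
\begin{equation}\label{eq:rule}
g\, s_x = s_{\alpha_g(x)}\, g|_x, \quad\text{where }
g|_x := g_{\alpha_g(x)}^{-1}\, g\, g_x \in A,
\end{equation}
for $g \in A$ and $x \in X$. For a word $w = x_1 \cdots x_j$, put
$s_w := s_{x_1} \cdots s_{x_j}$. Since
$(x\lambda,g) = s_x(\alpha_{g_x}^{-1}(\lambda), g_x^{-1}g)$, induction shows that
each element of $\Mm$ is uniquely of the form $s_w g$ with $g \in A$. Sending $w$
to the path underlying $s_w$ gives bijections $X^j \to v\Lambda^j$ which respect
initial segments. We use these to identify $v\Lambda^\infty$ with $X^\NN$, so that
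$s_w \cdot y = wy$.

\begin{dfn}
The \emph{Thompson group} $\Vv = \Vv(\alpha)$ consists of the pairs $(f,\kappa)$,
where $f$ is a homeomorphism of $X^\NN$ and $\kappa : X^\NN \to G$, for which
there are a code $\Cc$ and elements $\eta_w \in \Mm$ with
\[
f(wy) = \eta_w \cdot y \quad\text{and}\quad
\kappa(wy) = \gamma(\eta_w)\gamma(s_w)^{-1} \qquad (w \in \Cc,\ y \in X^\NN).
\]
The product is $(f,\kappa)(f',\kappa') := (ff', (\kappa \circ f')\kappa')$.
\end{dfn}

Subdividing $\Cc$ at $w$ and putting $\eta_{wx} := \eta_w s_x$ does not change
$(f,\kappa)$, and it follows that $\Vv$ is closed under products. If
$\eta_w = s_{w'}g_w$, then the words $w'$ form a code, and the elements
$s_w g_w^{-1}$, indexed by $w'$, describe the inverse. So $\Vv$ is a group. The
function $\kappa$ allows $\Vv$ to remember elements of $A$ which act trivially.

We embed $V$ in $\Vv$ by taking $\eta_w = s_{f(w)}$. For a nonempty word $w$ and
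$g \in A$, choose a code containing $w$, and define $\iota_w(g) \in \Vv$ by
$\eta_w = s_w g$ and $\eta_u = s_u$ for $u \ne w$. Each $\iota_w$ is an injective
homomorphism. Let $\pi_w(g) \in V$ carry $wx$ to $w\alpha_g(x)$ for each
$x \in X$, and fix all points outside $wX^\NN$. The definitions and
\eqref{eq:rule} give
\begin{itemize}
\item[(R1)] $f\iota_w(g)f^{-1} = \iota_{w'}(g)$ if $f \in V$ carries $w$ to $w'$;
\item[(R2)] $[\iota_w(g), \iota_{w'}(g')] = 1$ if $w$ and $w'$ are incomparable;
and
\item[(R3)] $\iota_w(g) = \pi_w(g) \prod_{x \in X} \iota_{wx}(g|_x)$.
\end{itemize}

Fix distinct letters $o,o' \in X$. Choose $f_* \in V$ carrying $o$ to $o'$, and
$f_x \in V$ carrying $o$ to $ox$ for each $x \in X$. Let $Y$ be a finite
generating set for the subgroup of $V$ fixing $oX^\NN$ pointwise. These choices
depend only on $X$.

\begin{prop}\label{prp:presentation}
Let $B$ generate $A$, and let $P$ be the quotient of $V * A$ by the relations
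\[
[f,g] = 1, \qquad [g, f_* g' f_*^{-1}] = 1, \qquad
g = \pi_o(g) \prod_{x \in X} f_x\, g|_x\, f_x^{-1}
\]
for $f \in Y$ and $g,g' \in B$, the product being taken in a fixed order. Then
the inclusion of $V$ and the map $\iota_o$ induce an isomorphism $P \to \Vv$.
\end{prop}
\begin{proof}
The homomorphism exists by (R1)--(R3). Every element of $\Vv$ has the form
\begin{equation}\label{eq:form}
f \prod_{w \in \Cc} \iota_w(g_w),
\end{equation}
where $f \in V$, $g_w \in A$ and $\Cc$ is a code of nonempty words: if
$\eta_w = s_{w'}g_w$, let $f$ carry each $w$ to $w'$. By (R1), the homomorphism is
surjective.

For $g \in A$ and $w$ nonempty, define $\iota_w(g) \in P$ to be $fgf^{-1}$, where
$f \in V$ carries $o$ to $w$. The first family of relations shows that this does
not depend on $f$, and so (R1) holds in $P$. The second family gives (R2) for the
pair $(o,o')$, and hence for all incomparable pairs by Section~\ref{sec:V}. By
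\eqref{eq:rule}, the map $g \mapsto (\alpha_g|_X, (g|_x)_{x \in X})$ is a
homomorphism from $A$ to $\Sym(X) \ltimes A^X$. So (R1) and (R2) imply that the
right-hand side of (R3) is a homomorphism from $A$ to $P$. The third family of
relations therefore gives (R3) for $w = o$ and all $g \in A$, and conjugation
gives it for all $w$.

Now consider expressions \eqref{eq:form} in $P$. Using (R2) and (R3), we can
subdivide $\Cc$ until it is $X^j$, for any large $j$. This multiplies $f$ on the
right by an element of $V$ which carries the words of length $j$ to one another.
So we may always assume that $f$ carries each $w \in \Cc$ to a nonempty word.

The set of elements of the form \eqref{eq:form} contains $1$ and is closed under
left multiplication by $V$. Let $g \in A$. Repeated use of (R3) gives
$\iota_o(g) = f' \prod_{u \in f(\Cc)} \iota_u(g'_u)$ with $f' \in V$, where
$g'_u = 1$ unless $u$ begins with $o$. By (R1) and (R2),
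\[
\iota_o(g)\, f \prod_{w \in \Cc} \iota_w(g_w)
 = f'f \prod_{w \in \Cc} \iota_w(g'_{f(w)}\, g_w).
\]
Hence every element of $P$ has the form \eqref{eq:form}.

Suppose that such an element is trivial in $\Vv$. It maps $wX^\NN$ onto
$f(w)X^\NN$, so $f(w) = w$ for all $w \in \Cc$, and $f = 1$. Its function
$\kappa$ then takes the value $\gamma(s_w) g_w \gamma(s_w)^{-1}$ on $wX^\NN$, so
each $g_w = 1$. Thus the element is trivial in $P$.
\end{proof}

\begin{theorem}\label{thm:simplicity}
The following are equivalent.
\begin{enumerate}
\item The commutator subgroup $\Vv'$ of $\Vv(\alpha)$ is simple.
\item The $1$-graph $\Lambda$ is $\alpha$-aperiodic.
\item The stabiliser $A$ acts faithfully on $v\Lambda^\infty$.
\end{enumerate}
\end{theorem}
\begin{proof}
Taking $p = q = 0$ in the definition shows that (2) implies (3). Assume (3), and
suppose that $\sigma^p \circ \alpha_g$ and $\sigma^q \circ \alpha_h$ agree on
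$v'\Lambda^\infty$ for some vertex $v'$. Fix $\lambda \in v'\Lambda^j$ with
$j \ge p,q$. The two maps take the cylinder set of $\lambda$ onto cylinder sets
of paths of lengths $j-p$ and $j-q$. Every vertex receives more than one edge, so
distinct paths have distinct cylinder sets, and $p = q$. It follows that
$\alpha_g$ and $\alpha_h$ agree on $s(\lambda)\Lambda^\infty$. By transitivity,
$h^{-1}g$ is conjugate to an element of $A$ acting trivially on
$v\Lambda^\infty$, so $g = h$. This proves (2).

Note that $V \subset \Vv'$ because $V$ is perfect. Suppose that some $g \ne 1$ in
$A$ acts trivially. Then $[\iota_o(g), f_*] = \iota_o(g)\iota_{o'}(g)^{-1}$ is a
nontrivial element of $\Vv'$ which acts trivially on $X^\NN$. Since $V$ acts
nontrivially, $\Vv'$ is not simple. So (1) implies (3).

Finally, assume (3). If $(f,\kappa) \in \Vv$ and $f$ is the identity, then each
$\eta_w$ is $s_w g_w$ with $g_w$ acting trivially, so $\kappa = 1$. Thus $\Vv$
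acts faithfully on $X^\NN$. For a word $w$, let $V_w \cong V$ be the subgroup of
$V$ supported in $wX^\NN$. Let $N$ be a normal subgroup of $\Vv'$ containing an
element $h \ne 1$, and choose $w$ such that $h(wX^\NN)$ is disjoint from
$wX^\NN$. For $f,f' \in V_w$, the element $hf^{-1}h^{-1}$ commutes with $f'$, and
so $[f,f'] = [[f,h],f'] \in N$. Hence $N \cap V$ is nontrivial, and
$V \subset N$ because $V$ is simple.

Let $N_0 \subset N$ be the normal closure of $V$ in $\Vv'$. As $V$ is simple,
$N_0$ is also the normal closure of $V_{o'}$ in $\Vv'$. The group $\iota_o(A)$
centralises $V_{o'}$ and normalises $\Vv'$, so it normalises $N_0$. Since $V$ and
$\iota_o(A)$ generate $\Vv$, the subgroup $N_0$ is normal in $\Vv$. By (R1), the
maps $\iota_o$ and $\iota_{o'}$ agree modulo $N_0$, so (R2) shows that $\Vv/N_0$
is abelian. Hence $\Vv' \subset N_0 \subset N$, which proves (1).
\end{proof}

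\section{Recognising simple groups}\label{sec:main}

We now combine the two constructions. Let $R$ be the group of
Theorem~\ref{thm:links}, and fix once and for all an embedding
$R \le \GL_d(\ZZ)$ with $d \ge 2$.

\begin{theorem}\label{thm:main}
From $n \in \NN$ one can compute finite presentations of groups $H_n$ and $S_n$
such that
\begin{enumerate}
\item if $n \in \Inf$, then $H_n$ embeds in $R$ and $S_n$ is an infinite simple
group; and
\item if $n \notin \Inf$, then $S_n$ is not simple, and both $H_n$ and $S_n$ have
unsolvable word problem.
\end{enumerate}
\end{theorem}

To prove this, we turn a representation into an action on a $1$-graph. We use the
affine action underlying \cite{Sco2}.

\begin{lemma}\label{lem:envelope}
From a finite presentation of a group $H$ and a homomorphism
$\rho : H \to \GL_d(\ZZ)$, one can compute a finite presentation of an infinite
group $S(\rho)$ which is simple if and only if $\rho$ is injective. If $H$ has
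unsolvable word problem, then so does $S(\rho)$.
\end{lemma}
\begin{proof}
Let $\Lambda$ be the $1$-graph whose vertices are the cosets $y + 2^j\ZZ^d$ with
$y \in \ZZ[1/2]^d$ and $j \in \ZZ$, and in which $y + 2^j\ZZ^d$ receives one edge
from each coset of $2^{j+1}\ZZ^d$ that it contains. The group
$G := \ZZ[1/2]^d \rtimes (H \times \ZZ)$ acts on $\ZZ[1/2]^d$ by
\[
(y,h,j) \cdot z := y + 2^j\rho(h)z.
\]
This induces a vertex-transitive action $\alpha$ on $\Lambda$. The stabiliser of
$v := \ZZ^d$ is $A = \ZZ^d \rtimes_\rho H$, and we can write down a finite
presentation of it. Identify $X$ with $\{0,1\}^d$, and take $g_x := (x,1_H,1)$.
For $g = (y,h) \in A$, the rule \eqref{eq:rule} becomes
\begin{equation}\label{eq:carry}
\alpha_g(x) = x' \quad\text{and}\quad g|_x = (y',h),
\quad\text{where } y + \rho(h)x = x' + 2y'
\end{equation}
with $x' \in X$ and $y' \in \ZZ^d$. Since $d$ is fixed, so is the finitely
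presented group $V$. Hence Proposition~\ref{prp:presentation} and
\eqref{eq:carry} let us compute a finite presentation of $\Vv = \Vv(\alpha)$.

We claim that $\Vv/\Vv'$ is finite. Write $\bar g$ for the class of $\iota_o(g)$.
These classes generate $\Vv/\Vv'$, and (R1) and (R3) give
$\bar g = \sum_{x} \overline{g|_x}$. If $g$ is a standard basis vector of
$\ZZ^d$, then $g|_x = g$ for half of the letters $x$, and $g|_x$ is trivial for
the others. So $(2^{d-1}-1)\bar g = 0$, and $\ZZ^d$ has finite image. If
$h \in H$, then \eqref{eq:carry} shows that $(2^d - 1)\bar h$ lies in that image.
Thus $\Vv/\Vv'$ is a finitely generated abelian torsion group, as required.

Put $S(\rho) := \Vv'$. It contains $V$, so it is infinite. We can compute the
finite quotient $\Vv/\Vv'$ from the presentation of $\Vv$, and the
Reidemeister--Schreier process \cite[Section~II.4]{LS} then gives a finite
presentation of $S(\rho)$.

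The space $v\Lambda^\infty$ is $\ZZ_2^d$, where $\ZZ_2$ denotes the $2$-adic
integers, and $(y,h) \in A$ acts on it by $z \mapsto y + \rho(h)z$. This action
is faithful if and only if $\rho$ is injective, so Theorem~\ref{thm:simplicity}
gives the assertion about simplicity. Lastly, $\iota_o$ embeds $H$ in $\Vv$, and
solvability of the word problem passes from $\Vv'$ to its finite extension $\Vv$,
and from $\Vv$ to its finitely generated subgroups.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prp:machine} to the machine $M_n$ of Lemma~\ref{lem:clock}
to obtain a list $\Ll_n$. Let $H_n := H(\Ll_n)$, let $\rho_n : H_n \to R$ be the
homomorphism of Theorem~\ref{thm:links}, and let $S_n := S(\rho_n)$.

If $n \in \Inf$, then $C(\Ll_n) = \ZZ^3$, so $\rho_n$ is injective. If
$n \notin \Inf$, then $C(\Ll_n) \ne \ZZ^3$, so $\rho_n$ is not injective;
moreover $H_n$ has unsolvable word problem. In both cases the assertions about
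$S_n$ follow from Lemma~\ref{lem:envelope}.
\end{proof}

\begin{cor}\label{cor:complete}
The set of finite presentations of simple groups is $\Pi^0_2$-complete.
\end{cor}
\begin{proof}
A presentation defines a simple group if and only if the group is nontrivial and,
for every word $w$, either $w = 1$ or adjoining the relator $w$ gives the trivial
group. Triviality of a word and triviality of a finitely presented group are
$\Sigma^0_1$ conditions, so the set is $\Pi^0_2$. Theorem~\ref{thm:main} reduces
$\Inf$ to it.
\end{proof}

\begin{rmk}
Theorem~\ref{thm:main} reduces $\Inf$ to every property of finitely presented
groups which holds for infinite simple groups and implies solvability of the word
problem. Using $H_n$ in place of $S_n$, we may replace infinite simple groups by
subgroups of $R$ in this statement.
\end{rmk}

\begin{example}
Let $T : \ZZ \to \ZZ$ be the Collatz map, given by $T(2h) = h$ and
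$T(2h+1) = 3h+2$. Apply Lemma~\ref{lem:affine} with $Q = \{0\}$ to these two
families, together with single edges joining $0$ to the periodic points $1$,
$-1$, $-5$ and $-17$. The resulting finitely presented group $S(\rho)$ is simple
if and only if every $T$-orbit in $\ZZ$ enters one of the five known cycles.
\end{example}

\section{Dehn functions}\label{sec:dehn}

In this section we show that the relations in our simple groups can be
arbitrarily hard to derive, although they are easy to test.

Given a finite presentation, the \emph{area} of a word representing $1$ is the
least number of conjugates of relators and their inverses whose product is freely
equal to it. The \emph{Dehn function} $\delta(j)$ is the largest area of such a
word of length at most $j$. We write $\delta \preceq \phi$ if there is an integer
$N$ such that $\delta(j) \le \phi_N(j) := N\phi(Nj+N) + Nj + N$ for all $j$.

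\begin{theorem}
Let $\phi : \NN \to \NN$ be recursive and nondecreasing.
\begin{enumerate}
\item There is a finitely presented simple group with word problem in co-NP whose
Dehn function satisfies $\delta \not\preceq \phi$.
\item There is a finitely presented subgroup of $R$, and hence of $\GL_d(\ZZ)$,
whose Dehn function satisfies $\delta \not\preceq \phi$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Each generator of $S_n$, and each inverse of a generator, acts on $\ZZ_2^d$
by a homeomorphism which preserves $\ZZ^d$ and which maps each cylinder of some
code affinely onto a cylinder. These affine maps have rational coefficients and
can be computed from $n$. So there is a computable constant $j_n$ such that a word
of length $j$ acts affinely on each coset of $2^{j_n j}\ZZ_2^d$. An affine map on
such a coset is determined by its values on the integer vectors of the coset with
entries in $[0, 2^{j_n j + 1})$. Hence it is decidable, uniformly in $n$, whether
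a word acts trivially. For fixed $n$, a word acts nontrivially if and only if it
moves an integer vector with $O(j)$ digits, and the image of such a vector can be
computed in polynomial time.

If $n \in \Inf$, then $S_n$ acts faithfully, as we saw in the proof of
Theorem~\ref{thm:simplicity}, so its word problem is in co-NP. If
$n \notin \Inf$, then the action is not faithful, because the word problem is
unsolvable.

Suppose that the Dehn function of $S_n$ satisfies $\delta \preceq \phi$ for every
$n \in \Inf$. Then $n \in \Inf$ if and only if there exists $N$ such that every
word $w$ which acts trivially represents $1$ in $S_n$ with area at most
$\phi_N(|w|)$. Whether a word represents $1$ with at most a given area is
decidable, since only finitely many van Kampen diagrams need to be examined. So
$\Inf$ is $\Sigma^0_2$, a contradiction.

(2) We can decide whether $\rho_n(w) = 1$ by multiplying matrices, and $\rho_n$
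is injective if and only if $n \in \Inf$. So the preceding paragraph applies with
$H_n$ in place of $S_n$.
\end{proof}

\end{document}
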